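\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Mst}{\overline{\mathcal{M}}}
\newcommand{\Mc}{\overline{\mathrm{M}}}
\newcommand{\bL}{\overline{\Lambda}}
\DeclareMathOperator{\ord}{ord}
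\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\title[Contracting K3 tails]{Contracting K3 tails: a Hassett--Keel program for surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K3 tails play the same role in the moduli of surfaces of general type as elliptic tails in the moduli of curves. Starting from the KSBA compactification of any moduli space of surfaces of general type, we construct proper Deligne--Mumford stacks $\Mst(\alpha)$, $0\leq\alpha<\frac12$, in which K3 tails are successively replaced by non-log canonical triangle singularities. For $\alpha<\frac16$ we prove that $\kappa-\alpha\lambda$ is ample on the coarse space, where $\kappa$ is the CM class and $\lambda$ is the Hodge class. In this range there are nineteen possible walls, independently of $K^2$ and $\chi$. In particular, $42\kappa-\lambda$ is semiample on the normalization of every such KSBA compactification, and the constant $42$ is optimal. For Kunev surfaces, we prove that $6\kappa-\lambda$ is nef and not ample.
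\end{abstract}

\maketitle

\section{Introduction}

In \cite{CH88}, Cornalba and Harris proved that the class $\kappa-\alpha\lambda$ is ample on $\Mc_g$ exactly when $\alpha<1$. The obstruction at $\alpha=1$ comes from elliptic tails. Replacing these by cusps gives Schubert's space of pseudostable curves \cite{Sch91}. This is the first step of the Hassett--Keel program \cite{HH09,AFSW17}, which realizes the models obtained by increasing $\alpha$ as moduli spaces of curves with worse and worse singularities.

The counterpart of $\Mc_g$ for surfaces of general type is the compactification of Koll\'ar, Shepherd-Barron, and Alexeev \cite{KSB88,Ale94,Kol23}. Its boundary may contain reducible surfaces with a K3 component. Gallardo, Pearlstein, Schaffler, and Zhang \cite{GPSZ24} found eight boundary divisors of this kind for I-surfaces. Using work of Kerr and Laza \cite{KL25}, Lee, Scattone, and Schaffler \cite{LSS26} determined the K3 tails of Kunev surfaces that come from semi-quasihomogeneous singularities, and they proposed to investigate K3 tails in other KSBA spaces. Here we treat all moduli spaces of surfaces of general type at once. We prove that K3 tails give the first obstruction to the ampleness of $\kappa-\alpha\lambda$, and that contracting them produces new projective moduli spaces.

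The cusp is replaced by Dolgachev's \emph{triangle singularities} $D_{p,q,r}$, which include Arnol'd's fourteen exceptional unimodal singularities. We call
\[
a=1-\frac1p-\frac1q-\frac1r>0
\]
the \emph{area} of $D_{p,q,r}$. A \emph{K3 tail} of area $a$ is a normal component with trivial dualizing sheaf, attached along a $\PP^1$ with three orbifold points of orders $p,q,r$. We say that a surface is \emph{$\alpha$-stable} if its singularities are semi-log canonical (slc) or triangle singularities of area at most $\alpha$, its log canonical modification is a stable pair, and it has no K3 tails of area at most $\alpha$. See Section~\ref{sec:tails} for the details.

Let $\cM$ be any integral locally closed substack of the moduli stack of canonical models of complex surfaces of general type. It can be a whole irreducible component, or a smaller locus such as that of Kunev surfaces.

\begin{theorem}
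\label{thm:proper}
For $0\leq\alpha<\frac12$, the $\alpha$-stable limits of surfaces in $\cM$ form a proper Deligne--Mumford stack $\Mst(\alpha)$. It is the KSBA compactification for $\alpha<\frac1{42}$, and it can change only when $\alpha$ reaches the area of a triple with $p+q+r\leq22$. Let $\Mc(\alpha)$ be the normalization of its coarse space. For $\alpha\leq\alpha'<\frac12$, contracting K3 tails defines a birational morphism $\Mc(\alpha)\to\Mc(\alpha')$.
\end{theorem}

We refer to these finitely many areas as \emph{walls}. Those below $\frac16$ are
\[
\tfrac1{42},\ \tfrac1{24},\ \tfrac1{20},\ \tfrac1{18},\ \tfrac1{15},\ \tfrac5{66},\ \tfrac1{12},\ \tfrac7{78},\ \tfrac2{21},\ \tfrac1{10},\ \tfrac5{48},\ \tfrac3{28},\ \tfrac{11}{102},\ \tfrac18,\ \tfrac2{15},\ \tfrac5{36},\ \tfrac3{20},\ \tfrac{11}{70},\ \tfrac7{44}.
\]
The first four introduce the singularities $E_{12},Z_{11},E_{13},Q_{10}$. Let $\kappa$ and $\lambda$ be the $\QQ$-line bundles whose degrees on a family $f\colon\cX\to B$ over a curve are $K_{\cX/B}^3$ and $\deg f_*\omega_{\cX/B}$. Our main result is the following.

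\begin{theorem}
\label{thm:ample}
For every rational $\alpha$ with $0\leq\alpha<\frac16$, the class $\kappa-\alpha\lambda$ is ample on the coarse space of $\Mst(\alpha)$, which is therefore projective. If $a<\frac16$ is a wall and $0<\varepsilon\ll1$, then $\kappa-a\lambda$ is semiample on $\Mc(a-\varepsilon)$ and defines the morphism $\Mc(a-\varepsilon)\to\Mc(a)$.
\end{theorem}

The first wall gives a Cornalba--Harris theorem for surfaces.

\begin{corollary}
\label{cor:42}
On the normalized KSBA compactification of $\cM$, the class $\kappa-\alpha\lambda$ is ample for $0\leq\alpha<\frac1{42}$, and $42\kappa-\lambda$ is semiample. The latter has degree zero on a curve if and only if the surfaces parametrized by the curve become isomorphic after contracting their K3 tails of type $(2,3,7)$. Such curves exist for I-surfaces.
\end{corollary}

For Kunev surfaces we also find the exact threshold. It is attained on the divisor $D(Z_{12})$ constructed in \cite{LSS26}.

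\begin{corollary}
\label{cor:kunev}
On the KSBA compactification of the moduli space of Kunev surfaces, $\kappa-\alpha\lambda$ with $\alpha\geq0$ is ample if and only if $\alpha<\frac16$. The wall-crossing morphism at $\alpha=\frac16$ contracts $D(Z_{12})$.
\end{corollary}

We outline the proofs. In Section~\ref{sec:families} we show that the stable reduction of an arbitrary one-parameter deformation of a triangle singularity is a tower of K3 tails. Conversely, a K3 tail of area less than $\frac12$ can be contracted in any smoothing. This is a global statement, which relies on the Hodge index theorem for the limit mixed Hodge structure. We deduce Theorem~\ref{thm:proper} in Section~\ref{sec:stacks}.

The main ingredient of Theorem~\ref{thm:ample} is a Noether inequality for the components of a limit surface (Theorem~\ref{thm:noether}). A component of volume $v$ carries at most $6v$ independent logarithmic $2$-forms, with two exceptions. The K3 tails are one of them. A component of the other kind shares its $2$-form with a neighbor, and so does not produce a wall. Section~\ref{sec:ample} turns this into a slope inequality. Semipositivity fails for families with triangle singularities, and we restore it by blowing up only those singular sections on which the relative canonical class is negative. The corollaries are proved in Section~\ref{sec:examples}.

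\begin{remark}
At $\frac16$ a new kind of tail appears, attached along a $\PP^1$ with four orbifold points of orders $2,2,2,3$. We do not contract these, and we do not prove projectivity for $\frac16\leq\alpha<\frac12$. Our analogy with the Hassett--Keel program concerns the classes $\kappa-\alpha\lambda$. We make no claim about the canonical class of the moduli space.
\end{remark}

\section{Preliminaries}

\subsection{Families and limits}

We follow \cite{KM98,Kol13,Kol23}. A \emph{family} is a flat projective morphism whose fibers are connected demi-normal $\QQ$-Gorenstein surfaces, such that the reflexive powers of the relative dualizing sheaf are flat and commute with base change. Over a smooth curve, if each point of each fiber is slc or Gorenstein, it suffices that the total space be $\QQ$-Gorenstein. The families with ample canonical class form an algebraic stack, locally of finite type \cite{AH11}.

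A \emph{limit} is a point $X$ of the closure of $\cM$ in this stack. In particular $K_X^2\geq1$. A \emph{smoothing} of $X$ is a family $\cX\to(B,0)$ over a smooth pointed curve with $X_0=X$ and with the other fibers in $\cM$. These fibers may have Du Val singularities. We write $t$ for a local parameter at $0$, and we shrink $B$ when needed.

The class $\kappa$ is $N^{-3}$ times the Deligne pairing $\langle\omega^{[N]},\omega^{[N]},\omega^{[N]}\rangle$, for $N$ sufficiently divisible. We set $\lambda=\det f_*\omega$; see Lemma~\ref{lem:hodge}.

\subsection{Triangle singularities}

\begin{definition}
A component $T$ of the reduced boundary of a surface pair $(Y,D)$ is a \emph{triangle curve} of type $(p,q,r)$ if the pair is plt along $T$, $T\cong\PP^1$, and the different is
\[
\Delta_T=\left(1-\tfrac1p\right)P_1+\left(1-\tfrac1q\right)P_2+\left(1-\tfrac1r\right)P_3,
\]
with $a=\deg(K_T+\Delta_T)>0$. We put
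\[
R=\bigoplus_{j\geq0}R_j,\qquad R_j=H^0(T,\lfloor j(K_T+\Delta_T)\rfloor),\qquad d_k=\sum_{j\leq k}\dim R_j.
\]
\end{definition}

Note that $R_1=R_2=0$ and $d_k=ak^2/2+O(k)$. Near $T$ we have the residue sequences
\begin{equation}
\label{eq:residue}
0\to\cO_Y(jK_Y+(j-1)T)\to\cO_Y(jK_Y+jT)\to\cO_T(\lfloor j(K_T+\Delta_T)\rfloor)\to0.
\end{equation}

A normal surface singularity $x\in X$ is a \emph{triangle singularity} of type $(p,q,r)$ if its minimal good resolution consists of a $(-1)$-curve and three disjoint smooth rational curves of self-intersections $-p,-q,-r$, each meeting it once. An example is the vertex of $\Spec R$ \cite{Dol74}. These singularities are Gorenstein with $p_g=1$, and the discrepancies on their minimal resolution all equal $-1$ \cite{Lau77}. A smoothable one has $p+q+r\leq22$ \cite{Wah81,Loo84}.

Contracting the three outer curves gives the log canonical modification $\pi\colon(Z,E)\to X$. Here $E$ is a triangle curve, and
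\[
E^2=-a,\qquad K_Z+E=\pi^*K_X-E.
\]
Let $I_j=\pi_*\cO_Z(-jE)$. Relative Kawamata--Viehweg vanishing gives $R^1\pi_*\cO_Z(-jE)=0$ for $j\geq2$. So \eqref{eq:residue} yields
\begin{equation}
\label{eq:graded}
I_j/I_{j+1}\cong R_j,\qquad\operatorname{length}\cO_X/I_{k+1}=d_k,\qquad\pi_*\omega_Z=\mathfrak m_x\omega_X.
\end{equation}

\begin{lemma}
\label{lem:adjacent}
In a one-parameter deformation of a triangle singularity of area $a$, a nearby fiber has at most one singular point that is not Du Val. This point is simple elliptic, a cusp, or a triangle singularity of area at most $a$.
\end{lemma}

\begin{proof}
The nearby fibers are normal and Gorenstein. The $L^2$-plurigenus $\delta_m$ of the triangle singularity is the colength of $I_{m+1}$, which is $d_m$. In particular $\delta_1=\delta_2=1$. By \cite{Ish86}, we have $\sum_y\delta_m(X_t,y)\leq\delta_m(X_0,x)$. A Gorenstein singularity that is not Du Val has $\delta_m\geq1$ for all $m$. If $\delta_1=\delta_2=1$, then it is simple elliptic, a cusp, or a triangle singularity \cite{Oku98}. The bound on the area follows by letting $m\to\infty$.
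\end{proof}

\subsection{Log terminal singularities of limits}

The klt singular points of a limit are T-singularities \cite[Section~3]{KSB88}. That is, they are Du Val or of type $\frac1{dn^2}(1,dnc-1)$ with $\gcd(n,c)=1$. We also need the following known description of non-normal points; compare \cite{KSB88,Hac04}.

\begin{lemma}
\label{lem:slt}
Let $\cX$ be a smoothing of $X$. Let $y\in X$ be a non-normal point over which the normalization of $X$, together with its conductor, is plt. Then either $y$ is an ordinary pinch point, or $\cX$ is analytically
\[
\{uv=h(z,t)\}\subseteq\tfrac1r(c,-c,1,0),
\]
with $h$ invariant and $h(z,0)=0$. In particular, if $K_X$ is not Cartier at $y$, then $X$ has two branches at $y$.
\end{lemma}

\begin{proof}
By \cite[Section~4]{KSB88}, the index one cover of $X$ is a normal crossing or pinch point. So the index one cover of $\cX$ is a hypersurface in $\CC^3\times\CC_t$, with a linear action of $\mu_r$ fixing $t$. The action on the hypersurface is free off the origin, since the general fiber is Gorenstein. Hence the equation is invariant, and no nontrivial element has eigenvalue $1$ on $\CC^3$. This prevents an element from exchanging the two branches of $uv=0$. For a pinch point with $r>1$, the invariance of the quadratic term forces the group to be $\{\pm1\}$, and then the cubic term is not invariant. We conclude by the equivariant Morse lemma.
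\end{proof}

\subsection{Previous results}

Pinkham \cite{Pin78} and Looijenga \cite{Loo84} described the negative weight smoothings of $\Spec R$ in terms of K3 surfaces. This is the local model for our contractions, and Lemma~\ref{lem:cone} is a form of Pinkham's construction. For I-surfaces, it was shown in \cite{GPSZ24} that the rational map to the GIT compactification forgets the tail at the general point of each of the eight divisors.

The class $\kappa$ is ample on KSBA spaces by Patakfalvi and Xu \cite{PX17}. Codogni, Tasin, and Viviani \cite{CTV23} proved slope inequalities for stable families in every dimension, and asked about the part of the nef cone spanned by the CM and Hodge classes; see also \cite{CPT25}. Their constants depend on a Cartier index, or on an effective bound for pluricanonical maps.

Noether inequalities for log surfaces are due to Tsunoda and Zhang \cite{TZ92} and to Liu \cite{Liu17}. Liu proved that the smallest volume of a log canonical surface of general type with a nonzero logarithmic $2$-form is $\frac1{143}$. The threshold $\frac16$ in Theorem~\ref{thm:noether} depends on the fact that the quotient singularities of a limit are T-singularities.

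\section{K3 tails and \texorpdfstring{$\alpha$}{alpha}-stable surfaces}
\label{sec:tails}

\begin{definition}
Let $X$ be a connected projective surface whose singularities are slc or triangle singularities. Let $(Z,E)\to X$ be the log canonical modification of its triangle points.
\begin{enumerate}
\item $X$ is \emph{prestable} if $K_Z+E$ is ample.
\item A \emph{K3 tail} of $X$ is a normal irreducible component $Y$ with $\omega_Y\cong\cO_Y$, whose conductor is a single triangle curve $T$, glued to another component of $X$. Its type and area are those of $T$.
\item $X$ is \emph{$\alpha$-stable} if it is prestable, its triangle points have area at most $\alpha$, and it has no K3 tail of area at most $\alpha$.
\end{enumerate}
\end{definition}

Suppose that $X$ is prestable. If we contract a union $E'$ of components of $E$, the log canonical class of the resulting pair pulls back to $K_Z+E+E'$. So it is ample by the Nakai--Moishezon criterion. In particular $K_X$ is ample. On a K3 tail, $K_X|_Y\sim T$ is ample and $T^2=a$. A K3 tail may be a degenerate K3 surface, and may itself contain a triangle point.

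\begin{lemma}
\label{lem:cone}
Let $Y$ be a reduced connected projective surface. Let $T\subseteq Y$ be a triangle curve of area $a$, and suppose that $\omega_Y$ is trivial near $T$.
\begin{enumerate}
\item We have $h^0(Y,kT)\leq d_k$ for all $k\geq0$.
\item Suppose that equality holds for all $k$. Then $T$ is semiample, and the induced contraction $Y\to\overline Y$ is an isomorphism near $T$. The surface $\overline Y$ is normal with $\omega_{\overline Y}\cong\cO_{\overline Y}$. It is log canonical except for at most one triangle point, of area at most $a$.
\item If $Y$ is normal and $T$ is ample, then equality holds for all $k$, and $\chi(\cO_Y)=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\bigoplus_kH^0(Y,kT)$, and let $s\in A_1$ be the equation of $T$. By \eqref{eq:residue} we have $A/sA\subseteq R$, which gives (1).

In (2) we have $A/sA=R$, so $T$ is semiample. As $T^2=a>0$, the contracted curves are disjoint from $T$. The complement of $T$ in $\overline Y=\Proj A$ is the fiber over $1$ of $s\colon\Spec A\to\mathbb A^1$. This is a deformation of $\Spec R$ with a contracting $\CC^*$-action, so Lemma~\ref{lem:adjacent} describes all the singularities of that fiber. The complement of a neighborhood of $T$ in $\overline Y$ is finite, so $\omega_{\overline Y}$ is trivial.

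In (3), $\omega_Y$ is trivial for the same reason. The vanishing theorem for normal surfaces \cite[Theorem~5.1]{Sak84} and duality give $H^1(Y,kT)=0$ for $k\neq0$. Then $H^1(\cO_Y)$ injects into $H^1(\cO_T)=0$. Now use \eqref{eq:residue}.
\end{proof}

\section{Creating and contracting K3 tails}
\label{sec:families}

\subsection{Stable reduction of a triangle singularity}

Let $\cX\to(B,0)$ be a family over a smooth curve whose fibers have slc or triangle singularities. Near the triangle points, $\cX$ is normal and Gorenstein. There we take the log canonical modification of $(\cX,X_0)$ \cite{OX12}, and we leave $\cX$ unchanged elsewhere. This gives $\pi\colon\cW\to\cX$. By semistable reduction, we may assume after a finite base change that $W_0$ is reduced.

Let $\cE$ be the reduced horizontal exceptional divisor. Then $(\cW,\cE)\to B$ is locally stable, and
\[
K_\cW+\cE=\pi^*K_\cX-G
\]
is $\pi$-ample. By the negativity lemma, $G$ is effective and its support is the whole exceptional locus. We call $(\cW,\cE)$ the \emph{stable reduction} of $\cX$. Its general fiber is the log canonical modification of the general fiber of $\cX$.

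\begin{proposition}
\label{prop:reduction}
The strict transform of $X_0$ in $\cW$ is its log canonical modification $Z$, and $(K_\cW+\cE)|_Z=K_Z+E$. For each triangle point $x\in X_0$, one of the following holds.
\begin{enumerate}
\item The fiber $\pi^{-1}(x)$ is a curve. Near it, $G=\cE$ is a family of triangle curves over $B$.
\item The morphism $\pi$ factors through $g\colon\cX_1\to\cX$, where $\cX_1$ is a family with slc or triangle singularities and with stable reduction $\cW$. The exceptional locus of $g$ is a K3 tail $Y=g^{-1}(x)$ of the same type as $x$. Moreover, for some integer $\ell>0$,
\begin{equation}
\label{eq:ell}
K_{\cX_1}=g^*K_\cX-\ell Y,\qquad\omega_\cX/g_*\omega_{\cX_1}\cong\CC[t]/(t^\ell).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We work over a neighborhood of $x$. Each exceptional curve in the strict transform of $X_0$ lies on a component of $G$. Hence it belongs to the boundary of the slc pair $(W_0,\cE_0)$, or it is a double curve shared with another component. By adjunction, the normalized strict transform with its reduced exceptional divisor is log canonical, and its log canonical class is ample over $X_0$. So it is $(Z,E)$.

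If $E$ belongs to the boundary, then $W_0=Z$ near $E$. Since $\pi^{-1}(x)$ is connected, it equals $E$. The other assertions in (1) follow from Lemma~\ref{lem:adjacent}, by looking at the general fiber.

Otherwise, $E$ is glued to a curve $T$ on another component. The gluing preserves the different, so $T$ is a triangle curve of the same type. In particular it meets no other double curve or boundary curve. Write $W_0=Z\cup Y'$, where $Y'=\pi^{-1}(x)$. The divisor $Y'$ is $\QQ$-Cartier, because it is proportional to $G$ near $T$ and it equals $W_0$ away from $Z$. At a general point of $T$, the threefold $\cW$ has equation $uv=t^\ell$. Thus
\[
Y'|_Z=E/\ell,\qquad Z|_{Y'}=T/\ell.
\]
Since $G|_Z=E$, we get $G=\ell Y'$ near $T$. If $\Omega$ generates $\omega_{\cX/B}$ at $x$, then $t^\ell\Omega$ has divisor $\ell Z$ near $T$. Its restriction to $Y'$ therefore trivializes $\omega_{Y'}$ near $T$.

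Let $\fa_m=\pi_*\cO_\cW(-mY')$, let $\overline\fa_m$ be its image in $\cO_{X_0}$, and put $k=\lfloor m/\ell\rfloor$. The map $\varphi\mapsto(\varphi/t^m)|_{Y'}$ embeds $\fa_m/\fa_{m+1}$ into $H^0(Y',kT)$. We also have $\overline\fa_{m+1}\subseteq I_{k+1}$ and $\fa_{m+1}\cap(t)=t\fa_m$. By \eqref{eq:graded} and Lemma~\ref{lem:cone}~(1),
\[
d_k\leq\operatorname{length}\cO_{X_0}/\overline\fa_{m+1}=\dim\fa_m/\fa_{m+1}\leq h^0(Y',kT)\leq d_k.
\]
So equality holds throughout, and $\overline\fa_m=I_{\lceil m/\ell\rceil}$ for all $m$.

It follows that $\cO_\cW(-mY')$ is $\pi$-generated for sufficiently divisible $m$. Indeed, it is generated by lifts of $I_{m/\ell}$ along $E$, and by $t^m$ along $Y'\setminus E$. We obtain a morphism $\cW\to\cX_1=\Proj\bigoplus_m\fa_m$. It contracts the exceptional curves disjoint from $Z$, and it is an isomorphism near $Z$.

On the chart of $\cX_1$ defined by $t\in\fa_1$, the central fiber has coordinate ring $\varinjlim\fa_m/\fa_{m+1}=H^0(Y'\setminus T,\cO)$. So the exceptional surface $Y$ is the surface $\overline{Y'}$ of Lemma~\ref{lem:cone}~(2), and it is a K3 tail. Finally, $g_*\omega_{\cX_1}=\fa_\ell\,\omega_\cX$, and $\fa_m/\fa_{m+1}=\CC t^m$ for $m<\ell$. This gives \eqref{eq:ell}.
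\end{proof}

A K3 tail contains at most one triangle point. Iterating the proposition, we see that the components of $W_0$ over $x$ form a chain. They are extracted one at a time as K3 tails of non-increasing areas. If $X_0$ is prestable, then $K_\cW+\cE$ is ample on $W_0$. Hence the nearby fibers of $\cX$, and the central fibers of all the intermediate families, are prestable as well.

\begin{lemma}
\label{lem:hodge}
A prestable limit $X$ has the same $h^i(\cO)$ as the surfaces in $\cM$. If $x_1,\dots,x_s$ are its triangle points, then $H^0(\omega_X)\to\bigoplus_i\omega_X\otimes\CC(x_i)$ is surjective.
\end{lemma}

\begin{proof}
Take a smoothing, its stable reduction $\cW$, and let $q=h^1(\cO_{X_t})$. The surface $W_0$ is Du Bois, so $h^1(\cO_{W_0})=q$ \cite{KK10}. As $Z$ is attached to the rest of $W_0$ along disjoint copies of $\PP^1$, semicontinuity and the Leray and Mayer--Vietoris sequences give
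\[
q\leq h^1(\cO_X)\leq h^1(\cO_Z)\leq h^1(\cO_{W_0})=q.
\]
This proves the first claim. Since $\chi(\cO_X)=\chi(\cO_Z)+s$, we get $h^0(\omega_X)=h^0(\omega_Z)+s$. The second claim follows from \eqref{eq:graded}.
\end{proof}

In particular, for families of prestable limits over a reduced base, $f_*\omega$ is locally free and commutes with base change.

\subsection{Contraction of a K3 tail}

\begin{lemma}
\label{lem:index}
If $X$ is a limit and $N$ is a $\QQ$-line bundle on $X$, then $(N\cdot K_X)^2\geq N^2K_X^2$.
\end{lemma}

\begin{proof}
After subtracting a multiple of $K_X$, we may assume that $N\cdot K_X=0$. Choose a smoothing and a semistable model dominating it. The specialization map $H^2(X)\to H^2_{\lim}$ is a morphism of mixed Hodge structures, and it preserves intersection numbers. It sends $c_1(N)$ to a monodromy invariant rational class in $F^1\cap W_2$ that is orthogonal to the canonical class. Its image in $\mathrm{Gr}^W_2$ is thus a real $(1,1)$-class, primitive both for the polarization and for the logarithm of monodromy. By \cite[Theorem~6.16]{Sch73}, its square is not positive.
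\end{proof}

\begin{proposition}
\label{prop:contraction}
Let $\cX$ be a smoothing of a prestable surface $X$, and let $Y\subseteq X$ be a K3 tail of area $a<\frac12$. Then $Y$ can be contracted to a point by a morphism $\cX\to\cX'$, where $\cX'$ is again a smoothing of a prestable surface. The new point is a triangle singularity of the same type as $Y$, and $X'_0$ depends only on $X$ and $Y$.
\end{proposition}

\begin{proof}
Write $X=Y\cup_TZ$. Along $T$, Lemma~\ref{lem:slt} gives local equations $uv=t^\ell h_1(z,t)$, with $h_1(z,0)$ not identically zero. The tensor product of the orbifold normal bundles of $T$ in $Y$ and in $Z$ is an ordinary line bundle, since $uv$ is invariant. The functions $h_1(z,0)$ define a nonzero section of it. Its degree
\[
n=(T^2)_Y+(T^2)_Z=a+(T^2)_Z
\]
is therefore a non-negative integer.

Suppose that $n\geq1$. The $\QQ$-line bundles $\cO_Z(T)$ and $\cO_Y(\frac{n-a}aT)$ have the same degree on $T\cong\PP^1$, so they glue to some $N$ on $X$. We have $N\cdot K_X=n$ and $N^2=n(n-a)/a$. Lemma~\ref{lem:index} gives
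\[
K_X^2\leq\frac{na}{n-a}\leq\frac a{1-a}<1,
\]
a contradiction. So $n=0$ and each $h_1$ is a unit. Hence $Y$ is $\QQ$-Cartier on $\cX$.

The singularities of $Y$ on $T$ are $A_{p-1},A_{q-1},A_{r-1}$. By Lemma~\ref{lem:slt}, those of $Z$ are $\frac1p(1,1),\frac1q(1,1),\frac1r(1,1)$. After resolving them, $T$ has self-intersection $-a-\frac1p-\frac1q-\frac1r=-1$. So $T\subseteq Z$ contracts to a triangle point of a surface $X'$. The log canonical modification of $X'$ is a union of components of that of $X$, with the induced boundary. Hence $K_{X'}$ is ample and $X'$ is prestable.

Let $M=K_{\cX/B}+\ell Y$. It is trivial on $Y$ and restricts to $K_Z+2T$ on $Z$, so $M|_X$ is the pullback of $K_{X'}$. By Lemma~\ref{lem:cone}~(3), we have $\chi(\cO_X)=\chi(\cO_Z)+1=\chi(\cO_{X'})$. Therefore, for large and divisible $m$,
\[
h^0(X,mM)=\chi(X',mK_{X'})=\chi(X,mM)=h^0(X_t,mK_{X_t}).
\]
Thus all the sections of $mM|_X$ lift to $\cX$. So $M$ is relatively semiample, and its ample model $\cX'$ has central fiber $X'$.
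\end{proof}

It follows that the area of such a K3 tail is a wall.

\section{The moduli stacks \texorpdfstring{$\Mst(\alpha)$}{M(alpha)}}
\label{sec:stacks}

Throughout this section, $\alpha<\frac12$.

\begin{proposition}
\label{prop:open}
The $\alpha$-stable limits form an open substack $\Mst(\alpha)$ of the closure of $\cM$.
\end{proposition}

\begin{proof}
The conditions are constructible, since normalizations and resolutions can be formed in families after stratifying the base. So it suffices to take a family of limits $\cX\to(B,0)$ with $X_0$ $\alpha$-stable, and to show that the general fiber is $\alpha$-stable. It has the required singularities by Lemma~\ref{lem:adjacent} and the openness of the slc condition. We saw after Proposition~\ref{prop:reduction} that it is prestable.

Suppose that the general fiber has a K3 tail of area $a\leq\alpha$. After a base change, these tails sweep out a component $\cY$ of the normalization of $\cX$, with conductor $\cT$. The pair $(\cY,\cT)\to B$ is locally stable near $\cT$, because triangle points are normal. By adjunction, the normalization of $\cT$ with its different is a stable family of weighted pointed curves. Its general fiber is rigid, so its central fiber is the same pointed curve. By inversion of adjunction, $T_0$ is a triangle curve on $Y_0$.

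A trivialization of the canonical sheaf of the generic fiber, multiplied by a power of $t$, trivializes $\omega_{\cY/B}$ near $\cT$. So $\cT$ is $\QQ$-Cartier, and Lemma~\ref{lem:cone} applies to $Y_0$. The direct image of $\cO_\cY(k\cT)$ has rank $d_k$, and its fiber at $0$ injects into $H^0(Y_0,kT_0)$. By Lemma~\ref{lem:cone}~(1), this injection is an isomorphism. Hence $\cT$ defines a contraction $\cY\to\cY'$, which is an isomorphism near $\cT$ and over $B\setminus\{0\}$. The central fiber $Y'_0$ is as in Lemma~\ref{lem:cone}~(2).

Let $(\cW,\cE)$ be the stable reduction of $\cY$. Since $X_0$ is prestable, $K_\cW+\cE+\cT$ is ample over $B$. So $\cW$ is also the stable reduction of $\cY'$. By Proposition~\ref{prop:reduction}, $W_0$ is a chain $W^0\cup\dots\cup W^s$ with $T_0\subseteq W^0$. Contracting $\cE$ and $W^{i+1},\dots,W^s$ gives an intermediate family $\cY'_i$, with $\cY'_0=\cY'$.

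Each two-dimensional fiber of $\cW\to\cY$ meets the rest of $W_0$ in one curve, and does not contain $W^0$. So the vertical divisors contracted in $\cY$ are $W^{i+1},\dots,W^s$ for some $i$. Then $\cY$ and $\cY'_i$ are isomorphic in codimension one, and both have ample log canonical class. Hence they are isomorphic. The image of $W^i$ is therefore a K3 tail of $X_0$ of area at most $a$. (If $i=0$, the curve $T_0$ is not glued to itself, because $K_{X_0}^2>a$.) This contradicts the $\alpha$-stability of $X_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Two distinct K3 tails of area at most $\alpha$ in a prestable limit $X$ are disjoint. Otherwise they would be glued to each other and make up all of $X$, giving $K_X^2\leq2\alpha<1$. So contracting one of them leaves the other a K3 tail, and the two contractions commute. By Proposition~\ref{prop:contraction}, we can contract such tails until none are left. The result is an $\alpha$-stable limit $X^{(\alpha)}$. By induction on the number of components, neither $X^{(\alpha)}$ nor the set of contracted components depends on the order.

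Take a family in $\cM$ over a punctured curve. After a base change it has a KSBA limit, and the process above gives an $\alpha$-stable limit. Conversely, let $\cX$ be any extension with $\alpha$-stable central fiber. Its stable reduction is the KSBA extension. By Proposition~\ref{prop:reduction}, $\cX$ is obtained from it by successively contracting K3 tails of area at most $\alpha$. So any two $\alpha$-stable extensions are isomorphic in codimension one after a base change. They are then isomorphic, because their canonical classes are ample.

In particular, the log canonical modification $(Z,E)$ of an $\alpha$-stable limit $X$ is a union of components of a KSBA limit. These pairs are bounded \cite{Ale94}, and the contraction of $E$ spreads out over a finite stratification of the base. So $\Mst(\alpha)$ is of finite type. It is Deligne--Mumford, since $\operatorname{Aut}(X)=\operatorname{Aut}(Z,E)$ is finite. The valuative criteria can be checked on arcs whose generic point lies in the dense open substack $\cM$, so $\Mst(\alpha)$ is proper. It changes only at the walls, as these are the only possible areas of the triangle points and K3 tails involved.

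Finally, let $\alpha\leq\alpha'<\frac12$. If an arc in $\cM$ has limit $X$ in $\Mst(\alpha)$, then its limit in $\Mst(\alpha')$ is $X^{(\alpha')}$. So the closure of the graph of the rational map from $\Mc(\alpha)$ to the coarse space of $\Mst(\alpha')$ maps bijectively onto $\Mc(\alpha)$. By Zariski's main theorem, the rational map is a morphism. It lifts to the normalization $\Mc(\alpha')$.
\end{proof}

\begin{lemma}
\label{lem:pullback}
If $a<\frac12$ is a wall, then $\kappa-a\lambda$ on $\Mc(a)$ pulls back to $\kappa-a\lambda$ on $\Mc(a-\varepsilon)$.
\end{lemma}

\begin{proof}
The two $\QQ$-line bundles are identified over $\cM$. We check that this identification has order zero along every arc with generic point in $\cM$. By prestability, a K3 tail containing a triangle point of area $a$ has area greater than $a$. So the two extensions of the arc differ by contractions $g\colon\cX_1\to\cX$ of K3 tails $Y$ of area exactly $a$. By \eqref{eq:ell}, passing from $\cX_1$ to $\cX$ increases $\kappa$ by $\ell K_{\cX_1}^2\cdot Y=\ell a$. By \eqref{eq:ell} and Lemma~\ref{lem:hodge}, it increases $\lambda$ by $\ell$.
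\end{proof}

\section{Classification of the components of small volume}
\label{sec:noether}

\begin{theorem}
\label{thm:noether}
Let $Y$ be a normal projective surface and let $D$ be a reduced divisor such that $L=K_Y+D$ is ample. Assume that $(Y,D)$ is log canonical except for triangle points off $D$, and that the klt singular points off $D$ are T-singularities. Put $h=h^0(Y,L)$. Then one of the following holds.
\begin{enumerate}
\item $L^2\geq h/6$.
\item $h=1$, $\omega_Y\cong\cO_Y$, and $D$ is a triangle curve.
\item $h=1$, $L^2\geq\frac1{12}$, and $D$ is a union of triangle curves and one other curve $D^*$. A generator of $H^0(Y,L)$ has nonzero residue along $D^*$, and the different on the normalization of $D^*$ has exactly one non-integral coefficient.
\end{enumerate}
\end{theorem}

The constant $\frac16$ is sharp. The K3 surface $X_{18}\subseteq\PP(1,2,6,9)$, with the curve cut out by the variable of weight one, has $L^2=\frac16$ and is in neither (2) nor (3). The proof takes up the rest of this section.

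\subsection{The minimal resolution}

Let $\mu\colon S\to Y$ be the minimal resolution. We keep writing $L$ for $\mu^*L=K_S+\Delta$. The coefficients $b_A$ of $\Delta$ lie in $[0,1]$. The following facts come from the classification of log canonical surface singularities \cite[Section~4.1]{KM98}.

\begin{itemize}
\item[(a)] If $0<b_A<1$, then $A$ is a smooth rational $\mu$-exceptional curve meeting at most two other components of $\Delta$. If $A^2=-n$, then $n\geq2$ and
\[
nb_A=n-2+(\Delta-b_AA)\cdot A.
\]
So the coefficients are concave along a chain of such curves, and $n=2$ if $b_A<\frac13$.
\item[(b)] A connected component of $\Delta$ with all coefficients less than $1$ is the chain of a singularity $\frac1{dn^2}(1,dnc-1)$ with $0<c<n$. Its first and last coefficients are $c/n$ and $1-c/n$, in some order. So they add up to $1$.
\end{itemize}

We may assume that $h\geq1$. Let $0\neq\sigma\in H^0(Y,L)$. As a rational $2$-form on $S$, it has a divisor of zeros $F$ and a reduced divisor of poles $\Gamma\leq\lfloor\Delta\rfloor$. The pullback of the divisor of the section $\sigma$ is
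\[
\Lambda=F+\Delta-\Gamma\sim_\QQ L.
\]

\begin{lemma}
\label{lem:third}
If $N$ is a nonzero nef integral divisor with $0\leq N\leq\Lambda$, then $L\cdot N\geq\frac13$.
\end{lemma}

\begin{proof}
By the Hodge index theorem, some component $A$ of $\Lambda$ has $A\cdot N\geq1$. It suffices to show that its coefficient $b$ in $\Lambda$ is at least $\frac13$. If not, then $b=b_A$, and $A$ is a $\mu$-exceptional $(-2)$-curve not contained in $N$. This gives the contradiction $0=\Lambda\cdot A\geq1-2b$.
\end{proof}

Suppose that $h\geq2$, and take $\sigma$ general. Let $M\leq\Lambda$ be the moving part. If $|M|$ is composed with a pencil, then $M$ is a sum of at least $h-1$ nef curves, and $L^2\geq(h-1)/3$. Otherwise $h\geq3$ and $L^2\geq M^2\geq h-2$. In both cases (1) holds. So from now on we assume that
\[
h=1,\qquad L^2<\tfrac16.
\]

A component of $D$ not contained in $\Gamma$ has coefficient at least $1$ in $\Lambda$. Hence $L$ has degree in $(0,\frac16)$ on it. The coefficients of its different are $1$ or of the form $1-\frac1m$, so it is a triangle curve. In particular:
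\begin{itemize}
\item[(c)] A component of $\Delta-\Gamma$ that is not $\mu$-exceptional meets three other components of $\Delta$.
\end{itemize}

Since $F\sim K_S+\Gamma$, a curve with negative intersection with $F$ is a $(-1)$-curve disjoint from $\Gamma$. Contracting such curves repeatedly, we obtain $\rho\colon S\to\overline S$ with $\rho_*F$ nef and $F=\rho^*\rho_*F+K_{S/\overline S}$. Lemma~\ref{lem:third} forces $\rho_*F=0$. Thus
\[
K_{\overline S}+\Gamma\sim0,\qquad F=K_{S/\overline S}=\sum_ek_ee.
\]

If $\rho$ is an isomorphism, then the divisor of the section $\sigma$ on $Y$ is a disjoint union of triangle curves. It is ample, so it is connected and meets every curve. Hence it is a single curve, equal to $D$, and (2) holds. We assume from now on that $\rho$ is not an isomorphism, and we prove (3).

\subsection{Reduction to a tree}

The divisor $\bL=\rho_*\Lambda$ is nef and big. Its support $\Theta$ is connected and has no component in common with $\Gamma$. A component $A$ of $\Theta$ has coefficient $b_A$, and
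\[
A^2=2p_a(A)-2+\Gamma\cdot A.
\]
The divisor $L$ is nef and has positive degree on every $(-1)$-curve. So the negativity lemma gives, for each $\rho$-exceptional curve $e$,
\begin{equation}
\label{eq:crepant}
0\leq b_e<\ord_e\bL-k_e.
\end{equation}

We call a component $A$ of $\Theta$ \emph{special} if it meets $\Gamma$, and \emph{light} if $b_A<\frac13$. A \emph{center} is a point of $\overline S$ blown up by $\rho$. By (a), a special curve has $b_A\geq\frac12$. The strict transform of a light curve is a $(-2)$-curve orthogonal to $\Lambda$, so it is disjoint from $F$. Hence a light curve contains no center, and it satisfies $A^2=-2$ and $\bL\cdot A=0$. It follows that
\begin{equation}
\label{eq:neighbor}
b_A\geq\min\left\{\tfrac13,\tfrac12b_{A'}\right\}\quad\text{whenever the components $A,A'$ of $\Theta$ meet.}
\end{equation}

\begin{lemma}
\label{lem:test}
Let $G$ be a nef effective divisor supported on $\Theta$, with multiplicity at most $m$ at every point. Then $\rho^*G\leq m\Lambda$. Consequently, $G\leq m\bL$ and $\bL\cdot G\leq mL^2<m/6$.
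\end{lemma}

\begin{proof}
The divisor $\rho^*G-m\Lambda$ is $\mu$-nef. By the negativity lemma, it suffices to compare coefficients along curves that are not $\mu$-exceptional. If such a curve is the strict transform of a component of $\Theta$, it has coefficient $1$ in $\Lambda$. If it is a $\rho$-exceptional curve $e$, then $\ord_eG\leq mk_e$, because $(\overline S,G/m)$ is canonical \cite[Theorem~4.5]{KM98}.
\end{proof}

\begin{lemma}
\label{lem:reduced}
There is no nonzero reduced connected nef divisor $G\leq\Theta$ with $\rho^*G\leq2\Lambda$.
\end{lemma}

\begin{proof}
Suppose that $G=\sum G_i$ is such a divisor. Then $b_{G_i}\geq\frac12$ and $0<\bL\cdot G<\frac13$. So $G\cdot G_i=0$ for all $i$. By \eqref{eq:neighbor}, any other component of $\Theta$ meeting $G$ has coefficient at least $\frac14$. Hence there is exactly one such component $A$. It is light and has $A\cdot G=1$. Say that it meets $G_1$.

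If $A$ met a further component, then \eqref{eq:neighbor} would give $2b_A\geq\frac12+\frac12b_A$, and $A$ would not be light. So $\Theta=G+A$ and $b_{G_1}=2b_A<\frac23$.

Let $b$ be the largest of the $b_{G_i}$. The effective divisor $bG-\sum b_{G_i}G_i$ has non-positive degree on each $G_i$ with $i\neq1$. So if the maximum is attained at such a $G_i$, then it is attained at its neighbors too. By connectedness $b=b_{G_1}$, and all the coefficients of $\bL$ are less than $\frac23$.

Suppose that $\Gamma\cdot G=0$. Then $G$ is a reduced curve in Kodaira's list of elliptic fibers, so its log canonical threshold is at least $\frac23$. Hence $(\overline S,\bL)$ is klt, and by \eqref{eq:crepant} the coefficients of $\Delta-\Gamma$ are less than $1$. Also $\Gamma$ is $\mu$-exceptional, as it is disjoint from $\Lambda$. So $D=0$. The singular points of $Y$ where $\sigma$ vanishes are klt, hence T-singularities, and the others are Gorenstein. Therefore $L^2=K_Y^2$ is an integer, a contradiction.

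Suppose that $\Gamma\cdot G>0$. Since $G^2=0$, adjunction gives $p_a(G)=0$, so $\Theta$ has normal crossings. By \eqref{eq:crepant}, the coefficients of $\Delta-\Gamma$ are less than $\frac23$. The connected component of $\Delta-\Gamma$ containing $A$ is a chain whose coefficients begin with $b_A,2b_A$. By (b), its other end must meet $\Gamma$. By concavity, each step along the chain, including the last one to $\Gamma$, increases the coefficient by at most $b_A$. So that end has coefficient at least $1-b_A>\frac23$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:tree}
The curve $\Theta$ is a normal crossing tree of smooth rational curves, and $\Gamma\cdot\Theta\leq1$.
\end{lemma}

\begin{proof}
Let $A$ be a component with $p_a(A)\geq1$, and let $m$ be its largest multiplicity. Then $A$ is nef, and the two previous lemmas give $m\geq3$. But then $\bL\cdot A\geq A^2/m\geq m-1-\frac2m>\frac m6$, contrary to Lemma~\ref{lem:test}. So all the components are smooth and rational. If $A\cdot A'\geq2$ for two of them, then $A+A'$ is nef and contradicts Lemma~\ref{lem:reduced}.

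Suppose that three components $G_1,G_2,G_3$, with coefficients $b_1,b_2,b_3$, pass through a point $z$. Their sum $G$ is nef. Let $e$ be the exceptional curve of the blow up of $z$. Every other exceptional divisor $e'$ over $\overline S$ satisfies $\ord_{e'}G\leq2k_{e'}$, because after this blow up the total transform of $G$ has normal crossings. If $z$ is not a center, or if $b_e>0$, the proof of Lemma~\ref{lem:test} therefore gives $\rho^*G\leq2\Lambda$. Indeed, in the latter case $e$ is $\mu$-exceptional or has coefficient $2$ in $\Lambda$. By Lemma~\ref{lem:reduced}, $z$ is a center and $b_e=0$.

Lemma~\ref{lem:test} with $m=3$ gives $b_i\geq\frac13$ and $\bL\cdot G<\frac12$. Since $G\cdot G_i=\Gamma\cdot G_i$, no $G_i$ is special. Any other component meeting $G$ has coefficient at least $\frac16$, so $(\Theta-G)\cdot G\leq2$. We may thus assume that $G_1$ meets only $G_2$ and $G_3$. The image of $L$ on the blow up of $z$ is nef, and its degree on the strict transform of $G_1$ is
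\[
(-2b_1+b_2+b_3)-(b_1+b_2+b_3-1)=1-3b_1.
\]
So $b_1=\frac13$. On $S$ we have $G_1^2\leq-3$. By (a), $G_1$ is then a whole connected component of $\Delta$, which contradicts (b).

Hence $\Theta$ has normal crossings. A cycle in $\Theta$ would be nef. So would a chain joining two special curves, or a single curve $A$ with $\Gamma\cdot A\geq2$. All of these are excluded by Lemmas~\ref{lem:test} and~\ref{lem:reduced}.
\end{proof}

\subsection{Study of the tree}

By \eqref{eq:crepant}, each blow up in $\rho$ takes place at a node of the total transform of $\Theta$. An \emph{arm} of $\Theta$ is a chain $A_1,\dots,A_{n-1}$ of non-special curves that meets the rest of $\Theta$ in only one point, which lies on $A_1$.

\begin{lemma}
\label{lem:arm}
An arm contains no center.
\end{lemma}

\begin{proof}
Let $A_0$ be the curve to which the arm is attached. If the claim fails, we can shorten the arm so that its only center is $A_0\cap A_1$. Assign the vector $(i,1)$ to $A_i$. To the exceptional curve of each blow up, assign the sum of the vectors of the two curves through the node. Define a function $\phi$ on these vectors by giving it the value $1-b_C$ on the vector of $C$, and set $\phi(n,1)=1$. If $C\neq A_0$ is a curve of the resulting chain on $S$, with vector $v$ and adjacent vectors $v',v''$, then
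\[
v'+v''=-C^2v,\qquad L\cdot C=-C^2\phi(v)-\phi(v')-\phi(v'').
\]
So $\phi$ extends to a concave piecewise linear function, which breaks exactly at the curves that are not $\mu$-exceptional.

Starting from $A_{n-1}$, let $e$ be the first curve that is not $\mu$-exceptional. It exists because the chain contains a $(-1)$-curve. By (c), $b_e=0$, so $e$ is $\rho$-exceptional. Its vector $(x,y)$ has $0<x<y$. The linear function with value $1$ at $(x,y)$ and at $(n,1)$ has value $(n-x)/(ny-x)$ at $(0,1)$. As $\phi$ breaks at $e$, this value is greater than $\phi(0,1)\geq0$. Hence $x<n$.

The curves preceding $e$ contract to a point off $D$. It is the cyclic quotient singularity of the cone spanned by $(x,y)$ and $(n,1)$. Its order is $ny-x$, and its index is $(ny-x)/g$, where $g=\gcd(n-x,y-1)$. For a cyclic T-singularity, the square of the index divides the order. This gives
\[
ny-x\leq g^2\leq(n-x)(y-1)<ny-x,
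\]
a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:noether}]
Start from a center, and move along $\Theta$ in both directions until the first curve that is special or has valence at least $3$. By Lemma~\ref{lem:arm}, such a curve exists on each side. Let $C$ be the resulting chain, including its two ends.

Every interior curve of the total transform of $C$ has coefficient less than $1$ in $\Delta$. Indeed, since $L$ is nef, an interior curve with coefficient $1$ has two neighbors with coefficient $1$. This would propagate along the whole chain, whereas a $\rho$-exceptional $(-1)$-curve in it has coefficient $0$ by (c).

At each non-special end of $C$, choose two neighbors outside $C$. Let $G$ be the sum of $2C$ and of the chosen curves. Then $G$ is nef, has degree $0$ on the components of $C$, and has multiplicity at most $4$. By Lemma~\ref{lem:test},
\begin{equation}
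\label{eq:four}
G\leq4\bL,\qquad\bL\cdot G\leq4L^2<\tfrac23.
\end{equation}
The number $\bL\cdot G$ is the sum of two contributions $\sum b_A\,(G\cdot A)$, taken over the curves $A$ lying beyond each end of $C$.

\smallskip
\noindent\textbf{Claim.} \emph{A non-special end $V$ contributes at least $\frac13$.}
\smallskip

Suppose not, and let $A_1,A_2$ be the chosen neighbors. We have $b_V\geq\frac12$. A fourth neighbor of $V$ would contribute at least $2\cdot\frac14$, and a special $A_i$ at least $\frac12$. So neither occurs. Moreover, every neighbor of $A_i$ other than $V$ is light. The coefficients are concave along light curves, so a path in $\Theta$ between two curves that are not light contains no light curve. Therefore all the curves beyond $A_1$ and $A_2$ are light.

A light curve contains no center, so it has valence at most $2$ by (a). If $A_i$ is not light, it also has valence at most $2$, since two further neighbors would contribute at least $2\cdot\frac16$. Thus $A_1$ and $A_2$ begin two arms, say of lengths $p-1\leq q-1$. By Lemma~\ref{lem:arm} and (c), they consist of $\mu$-exceptional $(-2)$-curves on $S$. Their coefficients are $b_V(1-j/p)$ and $b_V(1-j/q)$ for $j=1,2,\dots$.

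If $b_V<1$, then by (a) the curve $V$ and the two arms form a connected component of $\Delta$. Its end coefficients add up to $b_V(\frac1p+\frac1q)<1$, contrary to (b). So $b_V=1$. The third neighbor of $V$ on $S$ has coefficient less than $1$, hence
\[
0\leq L\cdot V<1-\tfrac1p-\tfrac1q.
\]
Then $q\geq3$, and the second curve of the longer arm contributes $1-\frac2q\geq\frac13$. This proves the claim.
\smallskip

At most one end is special, because $\Gamma\cdot\Theta\leq1$. So the claim and \eqref{eq:four} give $L^2\geq\frac1{12}$. They also show that one end $V$ is special and contributes less than $\frac13$. This end has no neighbor in $\Theta$ outside $C$, since such a neighbor would contribute at least $2\cdot\frac14$. If $b_V=1$, we would get $L\cdot V<0$. Hence $0<b_V<1$.

Let $D^*$ be the component of $\Gamma$ that meets $V$. It is the only component of $\Gamma$ that meets $\Lambda$, so it is the only one contained in $D$. The only non-integral coefficient of its different is $b_V$. Thus (3) holds.
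\end{proof}

\section{Ampleness of \texorpdfstring{$\kappa-\alpha\lambda$}{kappa - alpha lambda}}
\label{sec:ample}

Fix $0\leq\alpha<\frac16$, and let $\beta\leq\frac16$ be the first wall greater than $\alpha$. Let $f\colon\cX\to B$ be a family in $\Mst(\alpha)$ over a smooth projective curve. After a finite base change, we can form the stable reduction $(\cW,\cE)$ over all of $B$. It is a stable family, so $K_{\cW/B}+\cE$ is nef by \cite{Fuj18}.

\begin{proposition}
\label{prop:slope}
We have
\[
K_{\cX/B}^3-\alpha\deg f_*\omega_{\cX/B}\geq\left(1-\frac\alpha\beta\right)(K_{\cW/B}+\cE)^3.
\]
\end{proposition}

\begin{proof}
We make further base changes freely. The triangle points of the fibers then form a finite set together with sections $x_1,\dots,x_s$. These sections are disjoint by Lemma~\ref{lem:adjacent}. Let $a_i\leq\alpha$ be the area at the general point of $x_i$, and put
\[
k_i=K_{\cX/B}\cdot x_i,\qquad I=\{i\mid k_i<0\}.
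\]

\noindent\textbf{Step 1: a nef divisor.} Let $(\cW',\cE')\to\cX$ agree with the stable reduction over the sections $x_i$ with $i\in I$, and be an isomorphism elsewhere. Put $P=K_{\cW'/B}+\cE'$. The pullback of $P$ to $\cW$ is the sum of $K_{\cW/B}+\cE$ and an effective exceptional divisor. So $P$ can only be negative on a section $x_i$ with $i\notin I$, where its degree is $k_i\geq0$. Hence $P$ is nef, and
\begin{equation}
\label{eq:step1}
P^3\geq(K_{\cW/B}+\cE)^3.
\end{equation}

\noindent\textbf{Step 2: comparison with $\cX$.} By Proposition~\ref{prop:reduction}, there is a factorization $\cW'\xrightarrow{\pi}\cX'\to\cX$. The second map is a sequence of contractions of K3 tails, and the first one has $\pi^*K_{\cX'/B}=P+\cE'$. Let $a_{ij}\geq a_i$ be the areas of the tails lying over $x_i$, and let $\ell_{ij}$ be the corresponding integers in \eqref{eq:ell}. When a tail is extracted, the section meets it away from the gluing curve, with intersection number $1$. So the lift $x'_i$ of $x_i$ to $\cX'$ has canonical degree $k'_i=k_i-\sum_j\ell_{ij}$. Writing $\kappa$ and $\lambda$ for the degrees of these classes, \eqref{eq:ell} gives
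\[
\kappa(\cX)=\kappa(\cX')+\sum_{i,j}a_{ij}\ell_{ij},\qquad\lambda(\cX)\leq\lambda(\cX')+\sum_{i,j}\ell_{ij}.
\]

Each component of $\cE'$ is an isotrivial family of triangle curves, so $P^2\cdot\cE'=0$. Writing $K=\pi^*K_{\cX'/B}$, we also have $K^2\cdot\cE'=0$. Therefore
\[
\kappa(\cX')=K^2\cdot P=P^3+K\cdot P\cdot\cE'=P^3+\sum_{i\in I}a_ik'_i.
\]
Let $V$ be the kernel of the evaluation map from the Hodge bundle of $\cX'$ to $\bigoplus_{i\in I}\omega_{\cX'/B}|_{x'_i}$. Its local sections are sections of $\cO_{\cW'}(P)$. The evaluation map is generically surjective by Lemma~\ref{lem:hodge}, so $\lambda(\cX')\leq\deg V+\sum_{i\in I}k'_i$. Combining these formulas, we obtain
\begin{equation}
\label{eq:step2}
\kappa(\cX)-\alpha\lambda(\cX)\geq P^3-\alpha\deg V+\sum_{i\in I}(a_i-\alpha)k_i\geq P^3-\alpha\deg V.
\end{equation}

\noindent\textbf{Step 3: the inequality $P^3\geq\beta\deg V$.} Let $\cY_j$ be the components of the normalization of $\cW'$, and let $P_j$ be the pullback of $P$. We may assume that the general fibers $Y_j$ are irreducible. Let $D_j\subseteq Y_j$ be the sum of the conductor and of the restriction of $\cE'$. Then $L_j=K_{Y_j}+D_j$ is ample, and Theorem~\ref{thm:noether} applies. Put $h_j=h^0(L_j)$.

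Let $V_j$ be the image of $V$ in the direct image of $\cO_{\cY_j}(P_j)$. It has rank at most $h_j$. Let $\mu_j$ be the largest slope of a nonzero subsheaf of $V_j$ if this is positive, and $0$ otherwise. If $\mu_j>0$, then the maximal destabilizing subsheaf becomes nef after a twist of degree $-\mu_j$. So $P_j-\mu_jY_j$ is pseudoeffective in all cases. Intersecting with $P_j^2$ gives
\begin{equation}
\label{eq:component}
P_j^3\geq\mu_jL_j^2.
\end{equation}

In case (1) of Theorem~\ref{thm:noether} we have $L_j^2\geq\beta h_j$. In case (2) we have $D_j^2>0$, so $D_j$ belongs to the conductor. If moreover $L_j^2<\frac16$, then $D_j$ is not glued to itself, because the general fiber of $\cX$ has $K^2\geq1$. So $Y_j$ is a K3 tail of that fiber, and its area is a wall greater than $\alpha$. Hence $L_j^2\geq\beta h_j$ in case (2) as well.

Suppose that $Y_j$ is in case (3). The curve $D_j^*$ is not a triangle curve, so it belongs to the conductor. If it were glued to itself, the gluing involution would fix the unique non-integral point of its different. This would give a point with one branch at which the canonical class is not Cartier, contrary to Lemma~\ref{lem:slt}. It also cannot be glued to a triangle curve. So it is glued to a curve on a different component $Y_{j'}$. A section of $V$ that vanishes on $Y_{j'}$ has zero residue along $D_j^*$, so it vanishes on $Y_j$. If $Y_{j'}$ is also in case (3), then $D_j^*$ is glued to $D_{j'}^*$. In this situation $V_j$ and $V_{j'}$ are the same quotient of $V$, and $L_j^2+L_{j'}^2\geq\frac16$.

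Let $J$ consist of the indices in cases (1) and (2), together with one index from each pair of components in case (3) that are glued along their curves $D^*$. We have shown that $V$ injects into $\bigoplus_{j\in J}V_j$. So $V$ has a filtration whose graded pieces are subsheaves of these $V_j$, and $\deg V\leq\sum_{j\in J}h_j\mu_j$. By \eqref{eq:component},
\[
P^3=\sum_jP_j^3\geq\beta\sum_{j\in J}h_j\mu_j\geq\beta\deg V.
\]
Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ample}]
By Proposition~\ref{prop:slope}, $\kappa-\alpha\lambda$ is nef. By the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem~3.11]{Kol90}, it remains to show that it is big on every irreducible closed subspace of the coarse space. Choose a smooth projective variety $U$ with a map to $\Mst(\alpha)$ that is generically finite onto the given subspace.

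Over a dense open subset $U^\circ$, the log canonical modifications $(Z,E)$ of the fibers form a stable family. The induced map to the moduli space of stable pairs is generically finite, because $(Z,E)$ determines $X$. After replacing $U$ by an alteration, the stable family extends to $U$. Its CM class $\kappa'$ is big by \cite{PX17}.

By Proposition~\ref{prop:slope} and the uniqueness of stable limits, the class
\[
\kappa-\alpha\lambda-(1-\alpha/\beta)\kappa'
\]
has non-negative degree on every curve that meets $U^\circ$. So it is pseudoeffective by \cite{BDPP13}, and $\kappa-\alpha\lambda$ is big on $U$. This proves ampleness. The statement about the walls now follows from Lemma~\ref{lem:pullback}.
\end{proof}

\section{I-surfaces and Kunev surfaces}
\label{sec:examples}

The eight boundary divisors of \cite{GPSZ24} come from the following triangle singularities.
\begin{center}
\footnotesize
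\renewcommand{\arraystretch}{1.4}
\setlength{\tabcolsep}{3pt}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$E_{12}$&$Z_{11}$&$E_{13}$&$Z_{12}$&$E_{14}$&$W_{12}$&$Z_{13}$&$W_{13}$\\
\hline
$(2,3,7)$&$(2,3,8)$&$(2,4,5)$&$(2,4,6)$&$(3,3,4)$&$(2,5,5)$&$(3,3,5)$&$(3,4,4)$\\
\hline
$\frac1{42}$&$\frac1{24}$&$\frac1{20}$&$\frac1{12}$&$\frac1{12}$&$\frac1{10}$&$\frac2{15}$&$\frac16$\\
\hline
\end{tabular}
\end{center}
By \cite{GPSZ24}, in each of these divisors the K3 tail varies with $\mu-2$ moduli while the other component stays fixed, where $\mu$ is the Milnor number. So each divisor is contracted at the indicated wall.

\begin{proof}[Proof of Corollary~\ref{cor:42}]
Apply Theorem~\ref{thm:ample} at the wall $\frac1{42}$, whose only triple is $(2,3,7)$. The divisor associated with $E_{12}$ contains contracted curves.
\end{proof}

Recall that a Kunev surface has $K^2=p_g=1$. It carries an action of $H=(\mathbb Z/2\mathbb Z)^2$ whose quotient is $\PP^2$, and the three involutions are branched over two cubics and a line, respectively.

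\begin{proof}[Proof of Corollary~\ref{cor:kunev}]
We first show that nothing changes below $\frac16$. Otherwise, for some $\alpha<\frac16$ there is an $\alpha$-stable limit $X$ with a triangle point $x$. This point is unique by Lemma~\ref{lem:hodge}. Let $\cX$ be a smoothing by Kunev surfaces. After a base change, the action of $H$ extends to $\cX$ by separatedness. It fixes $x$ and $t$, so it is faithful on the germ of $X$ at $x$. The subgroup acting trivially on the triangle curve $E$ is cyclic. Hence some involution exchanges two of the three marked points of $E$. The only triples of area less than $\frac16$ with a repeated entry are $(2,5,5),(3,3,4),(3,3,5)$.

So near $x$ the family has an invariant equation $w^2=\varphi(y,z,t)$, with $H$ acting by signs on $w,y,z$. The curve $\varphi_0=\varphi(y,z,0)=0$ has a singularity $W_{12}$, $E_{14}$, or $Z_{13}$. In suitable coordinates, their principal parts are
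\[
z^4+y^5,\qquad z^3+y^8,\qquad y(z^3+y^5).
\]
None of these has an equation that is even in both variables, as one sees from the terms of degree $5$, $3$, and $4$, respectively. So $H$ does not act faithfully on $(y,z)$, and it contains $w\mapsto-w$. The fixed curve of this involution on $X_t$ contains the Milnor fiber $\Phi$ of $\varphi_0$, which has genus $6$, $7$, or $6$. The double quotient $\Phi/H$ is an open subset of a smooth cubic or a line.

The fixed locus of the residual involution of the $(y,z)$-plane is the origin or a smooth curve. In the second case, this curve is not a branch of $\varphi_0$, since $\varphi_0$ is invariant and reduced. For $Z_{13}$ it is therefore transverse to the smooth branch, which is invariant. So it meets $\varphi_0$ with multiplicity at most $5$, $8$, or $6$. The three singularities have $1$, $1$, and $2$ branches. After capping off the boundary of $\Phi$, the involution thus has at most $9$ fixed points. But a double cover from genus at least $6$ to genus at most $1$ has at least $10$ branch points. This is a contradiction.

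By Theorem~\ref{thm:ample}, $\kappa-\alpha\lambda$ is therefore ample on the KSBA compactification for $0\leq\alpha<\frac16$. The general surface in $D(Z_{12})$ contains the tail $X_{10,12}\subseteq\PP(1,4,5,6,6)$ \cite[Theorem~1.1]{LSS26}; here $Z_{12}$ refers to the singularity of the branch curve. The gluing curve passes through singularities $A_1,A_5,A_5$, so the tail has type $(2,6,6)$ and area $\frac16$. By \cite[Section~5]{LSS26}, the divisor has dimension $11$, while the other component has $6$ moduli. So $D(Z_{12})$ is contracted at the wall $\frac16$. By Lemma~\ref{lem:pullback}, $6\kappa-\lambda$ has degree zero on the contracted curves. Since $\kappa$ is ample, $\lambda$ is positive on them, and $\kappa-\alpha\lambda$ is not ample for $\alpha\geq\frac16$.
\end{proof}

\end{document}
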